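\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cyc}{cyc}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}
\title{Coalescing clusters and unitary designs on arbitrary circuit architectures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider circuits of Haar-random two-site gates on $n$ qudits of dimension $q$, with the gates placed in an arbitrary way. We prove that such a circuit is a unitary $2$-design with relative error $\varepsilon$ as soon as it consists of $O(\log(n/\varepsilon))$ consecutive blocks, each of which connects all the qudits. For qubits, $6.85\ln(18n/\varepsilon)$ blocks suffice. This proves the anticoncentration conjecture of Dalzell, Hunter-Jones and Brand\~ao for deterministic and for independently sampled gate positions. We also show that the conjecture fails for general random positions. For $q\geq24k^{2}$ we obtain $k$-designs from $O(\log(n/\varepsilon)+k\log k)$ blocks. The proofs rest on a Markov duality between the circuit and a process of moving and coalescing clusters.
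\end{abstract}

\section{Introduction}

Random quantum circuits are used in physics as minimal models of chaotic dynamics, and in computer science as a cheap substitute for Haar-random unitaries. The quality of the substitute is measured by its moments. A circuit whose $k$-th moments are close to those of the Haar measure is called an approximate unitary $k$-design. A consequence of the $2$-design property, known as anticoncentration, is that the outcomes of a measurement are spread over a positive fraction of their possible values.

The first general bounds came from spectral gaps. Harrow and Low \cite{HL} obtained $2$-designs on $n$ qubits from $O(n^{2})$ random gates, and Brand\~ao, Harrow and Horodecki \cite{BHH} treated higher moments. The dependence on $k$ was later improved in \cite{CHHLMT,BH}. A gap estimate alone leads to a depth linear in $n$, and this turned out to be far from optimal. Schuster, Haferkamp and Huang \cite{SHH} and LaRacuente and Leditzky \cite{LL} reached depth $O(\log n)$ by arranging the gates in specially chosen patches. A construction that is also nearly optimal in $k$ is given in \cite{LH}. For certain less structured time-periodic circuits, LaRacuente \cite{LaR} obtained nearly logarithmic depth for the weaker, additive notion of error.

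Much less is known when the positions of the gates are given rather than chosen. Dalzell, Hunter-Jones and Brand\~ao \cite{DHB} proved that anticoncentration always requires $\Omega(n\log n)$ gates, and that this order is attained on the ring and on the complete graph. For a general ``regularly connected'' architecture they obtained the bound $O(n^{2})$ and conjectured that $O(n\log n)$ gates suffice. The bounds for designs on general architectures in \cite{Generic,MH} are likewise at least quadratic in $n$. On the basis of extensive computations, Belkin, Allen and Clark \cite{BAC} proposed that the relevant measure of time is the number of times the circuit connects all the sites. They conjectured that no graph needs more such connections than the line, and that the line needs $\Theta(\log n)$ of them.

Below we show that $O(\log n)$ connections suffice for every sequence of gate positions. We do this for $k=2$ and every local dimension $q$, and for every $k$ when $q\geq24k^{2}$. Nothing is assumed about geometry, periodicity or the number of gates in a connection.

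A related structure appears in the solution of coalescing and annihilating random walks on the ring by Povolotsky, Tribe and Zaboronski \cite{PTZ}, which builds on \cite{PPTWZ}. There one finds two vectors $v,w$ such that the local dynamics preserves $v\otimes v$ and $w\otimes w$ and only moves the domain walls between them. The periodic boundary is then handled by taking the symmetric and skew-symmetric combinations of a tensor product and its image under $v\leftrightarrow w$. The second moment of a Haar gate is known to have a similar domain wall description \cite{NVH,HJ,DHB}. We use parity constraints, which can be written as similar combinations, on each cluster of a partition of the sites. On a general graph no Pfaffians survive, but the resulting functions evolve with nonnegative coefficients. They define a process of clusters, which is a strong stationary dual in the sense of Diaconis and Fill \cite{DF} and resembles the Fortuin--Kasteleyn representation \cite{FK}. Our estimate of the number of clusters is a dynamical version of the contraction arguments used for network reliability \cite{LP,Karger}.

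Section \ref{sec:model} contains the definitions, the results and some open questions. In Section \ref{sec:duality} we construct the dual process. In Section \ref{sec:count} we estimate the number of its clusters and prove Theorems \ref{thm:main} and \ref{thm:frame}. Random gate positions are treated in Section \ref{sec:random}, and higher moments in Section \ref{sec:higher}.

\section{Model, results and discussion}\label{sec:model}

Let $n\geq2$, and attach a copy of $\mathbb{C}^{q}$, $q\geq2$, to each site of $[n]=\{1,\dots,n\}$. A \emph{layout} is a sequence $e_{1},\dots,e_{s}$ of two-element subsets of $[n]$. The corresponding circuit is $U=U_{s}\cdots U_{1}U_{0}$. Here $U_{t}$ is a Haar unitary on the sites of $e_{t}$, $U_{0}$ is a product of Haar unitaries on single sites, and all these unitaries are independent. The factor $U_{0}$ does not change the law of $U$ if every site is touched by some gate.

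A sequence of gates is a \emph{connected block} if its pairs form a connected graph on the vertex set $[n]$. We say that a layout \emph{has $m$ blocks} if it is a concatenation of $m\geq1$ connected blocks.

Fix $k\geq2$. For a nonempty $A\subset[n]$ put
\[
\Phi_{A}(X)=\E\,V^{\otimes k}X(V^{\dagger})^{\otimes k},
\]
where $V$ is a Haar unitary on the sites of $A$. These maps are orthogonal projections for the Hilbert--Schmidt scalar product, and $\Phi_{A}\Phi_{B}=\Phi_{B}\Phi_{A}=\Phi_{B}$ for $A\subset B$. The $k$-th moments of the circuit and of the Haar measure are described by the channels
\[
\Phi=\Phi_{e_{s}}\cdots\Phi_{e_{1}}\Phi_{0},\qquad\Phi_{H}=\Phi_{[n]},\qquad\text{where }\Phi_{0}=\prod_{i=1}^{n}\Phi_{\{i\}}.
\]
We write $\Psi\preceq\Psi'$ if $\Psi'-\Psi$ is completely positive. This order is preserved by composition with completely positive maps. The \emph{relative error} $\varepsilon_{k}$ of the circuit is the least $\varepsilon\geq0$ such that
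\begin{equation}
(1-\varepsilon)\Phi_{H}\preceq\Phi\preceq(1+\varepsilon)\Phi_{H}.\label{eq:rel}
\end{equation}
The collision probability is $Z=\E\sum_{x}|\langle x|U|0\rangle|^{4}$, where the sum is over the product basis. Its Haar value is $Z_{H}=2/(q^{n}+1)$, and the circuit is \emph{anticoncentrated} if $Z\leq2Z_{H}$. By (\ref{eq:rel}), $|Z/Z_{H}-1|\leq\varepsilon_{2}$.

We use the constants
\begin{equation}
\lambda=\frac{2q}{q^{2}+1},\qquad\rho=\lambda+\frac{\lambda^{2}(1-\lambda)}{2},\qquad D=\frac{1+\lambda}{1-\lambda}.\label{eq:const}
\end{equation}
They are largest for qubits, where $\lambda=4/5$, $\rho=108/125$ and $D=9$. Our main result is the following.

\begin{thm}\label{thm:main}
For every layout with $m$ blocks,
\begin{equation}
\varepsilon_{2}\leq(1+D\rho^{m})^{n-1}-1.\label{eq:main}
\end{equation}
In particular, for $0<\varepsilon\leq1$ we have $\varepsilon_{2}\leq\varepsilon$ whenever $m\geq\ln(2Dn/\varepsilon)/\ln(1/\rho)$.
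\end{thm}

\begin{rem}\label{rem:sharp}
The order $\log n$ cannot be improved. Let $O$ and $E$ be the two layers of the brickwork on a ring of even length. The layout $(O,E),(E,O),(O,E),\dots$ with $m$ blocks gives the same circuit law as $m+1$ alternating layers. By \cite{DHB}, this brickwork needs $\ln n/\ln(1/\lambda)-O(1)$ layers to anticoncentrate. Hence the best coefficient of $\ln n$ in Theorem \ref{thm:main} lies between $1/\ln(1/\lambda)$ and $1/\ln(1/\rho)$. For qubits these numbers are about $4.48$ and $6.84$, and their ratio tends to one as $q\to\infty$.
\end{rem}

For another standard measure of convergence we can find the best coefficient. Let $F=\E|\tr(U^{\dagger}U')|^{4}$ be the frame potential, where $U'$ is an independent copy of $U$. Its Haar value is $2$. For the one-dimensional brickwork, a bound of the following form is due to Hunter-Jones \cite{HJ}.

\begin{thm}\label{thm:frame}
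For every layout with $m$ blocks, $F\leq2(1+\lambda^{2m})^{n-1}$. There is a nearest-neighbour layout on the line with $m$ blocks for which
\[
F\geq2+\Big(\frac{n}{2}-m-1\Big)\frac{\lambda^{2m}}{2\sqrt{m}}.
\]
\end{thm}

Thus, for fixed $\varepsilon$, the number of blocks that guarantees $F\leq2+\varepsilon$ is $\ln n/(2\ln(1/\lambda))+O(\ln\ln n)$. In this sense the line is asymptotically the slowest architecture.

Next, let the layout be random and independent of the Haar unitaries. Then $\Phi$ and $Z$ include the average over the layout. We say that a pair \emph{crosses} a set $R$ if exactly one of its sites is in $R$.

\begin{thm}\label{thm:iid}
Let $e_{1},\dots,e_{s}$ be independent and identically distributed, and let
\[
\varphi=\min_{\emptyset\neq R\subsetneq[n]}\Prob(e_{1}\text{ crosses }R).
\]
Then
\[
(1-\varphi)^{s}\leq\varepsilon_{2}\leq\big(1+De^{-(1-\rho)\varphi s/2}\big)^{n-1}-1.
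\]
\end{thm}

\begin{rem}
Since $\varphi\leq2/n$, for $n\geq3$ and $\varepsilon\leq1/n$ the number of gates needed to reach the error $\varepsilon$ is $\Theta(\varphi^{-1}\ln(1/\varepsilon))$, with absolute constants. If the gates are sampled uniformly from the edge set $\mathcal{E}$ of a connected graph, then $\varphi\geq1/|\mathcal{E}|$, so $O(|\mathcal{E}|\log(n/\varepsilon))$ gates suffice. For $k=2$ this is better than the bound $O(|\mathcal{E}|\log^{2}n)$ derived in \cite{BAC} from the conjecture on connections. A lower bound of the above type for two cliques joined by an edge appears in \cite{BAC}.
\end{rem}

Following \cite{DHB}, call an infinite, possibly random, layout \emph{$h$-regularly connected} if the following holds for every $t\geq0$ and every nonempty $R\subsetneq[n]$: conditionally on $e_{1},\dots,e_{t}$, with probability at least $1/2$ one of $e_{t+1},\dots,e_{t+hn}$ crosses $R$. Here $h$ is a positive integer. The conjecture of \cite{DHB} is that for fixed $h$ and $q$ the first $O(n\log n)$ gates of such a layout anticoncentrate.

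\begin{thm}\label{thm:regular}
Consider the first $s\geq1$ gates of an $h$-regularly connected layout, and put $\zeta=\exp\big(-\frac{1-\rho}{4}\lfloor s/(hn)\rfloor\big)$.
\begin{enumerate}
\item[(a)] If the layout is deterministic, or if its pairs are independent and identically distributed, then $\varepsilon_{2}\leq e^{Dn\zeta}-1$.
\item[(b)] In all cases $\Phi\succeq(1-n\zeta)\Phi_{H}$ for $k=2$. Hence the diamond distance between $\Phi$ and $\Phi_{H}$ is at most $2n\zeta$.
\item[(c)] For every $n\geq3$ there is a $2$-regularly connected random layout with
\[
Z/Z_{H}\geq2^{-\lceil s/n\rceil-1}\Big(\frac{2q}{q+1}\Big)^{n-2}\quad\text{for all }s\geq1.
\]
\end{enumerate}
\end{thm}

Part (a) proves the conjecture for these two classes of layouts, in the stronger form of relative-error designs. Part (c) shows that in general $\Omega(n^{2})$ gates may be needed, because rare layouts can dominate the average $Z$. By (b), this does not happen for the additive error.

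Our last result concerns higher moments. The condition on $q$ does not involve $n$.

\begin{thm}\label{thm:higher}
Let $k\geq2$, $q\geq24k^{2}$ and $0<\varepsilon\leq1$. Then $\varepsilon_{k}\leq\varepsilon$ for every layout with
\[
m\geq3\ln(4n\,k!/\varepsilon)
\]
blocks.
\end{thm}

\begin{rem}
Theorems \ref{thm:main} and \ref{thm:higher} give the order of magnitude conjectured in \cite{BAC}. They do not show that the line is exactly the worst case for the relative error. We expect that $1/\ln(1/\lambda)$ is the true coefficient in Remark \ref{rem:sharp}, but we have proved the corresponding statement only for the frame potential. We also leave open the analogue of Theorem \ref{thm:higher} for $k\geq3$ and small $q$.
\end{rem}

\section{Markov duality for the second moment}\label{sec:duality}

Until Section \ref{sec:higher} we take $k=2$ and write $\theta=1/q$, so that $\lambda=2\theta/(1+\theta^{2})$. We first replace the channel by a Markov chain on signs, and then construct its dual.

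\subsection{Channel--chain correspondence}

For $a\in\Omega=\{\pm1\}^{n}$ and $A\subset[n]$ put $a_{A}=\prod_{i\in A}a_{i}$, with $a_{\emptyset}=1$. Let $\mu$ be the product measure
\[
\mu(a)=\prod_{i=1}^{n}\frac{1+\theta a_{i}}{2},
\]
and for $\chi=\pm1$ let $\mu_{\chi}$ be $\mu$ conditioned on $a_{[n]}=\chi$. Let $M_{A}$ be the Markov kernel that resamples the signs in $A$ from $\mu$, conditionally on their product. On functions, $M_{A}$ acts as a conditional expectation, so it is an orthogonal projection in $L^{2}(\mu)$. In particular, it maps a measure $f\mu$ to $(M_{A}f)\mu$.

The use of symmetric and antisymmetric subspaces to evaluate $\varepsilon_{2}$ is due to \cite{BAC}. We need it in the following form.

\begin{lem}\label{lem:chain}
Let $M=M_{e_{1}}\cdots M_{e_{s}}$, averaged over the layout if the latter is random. For a real number $c$, we have $\Phi\preceq c\,\Phi_{H}$ if and only if $M(a,b)\leq c\,\mu_{\chi}(b)$ for all $a,b$, where $\chi=a_{[n]}$. The same holds with both inequalities reversed. Moreover, the linear maps $\Phi$ and $M$ have the same trace.
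\end{lem}

\begin{proof}
Let $S_{i}$ exchange the two copies of site $i$, and let $P_{a}=\prod_{i}(1+a_{i}S_{i})/2$. These are mutually orthogonal projections with $\tr P_{a}=q^{2n}\mu(a)$. The maps
\[
\Gamma_{ab}(X)=\tr(P_{a}X)\,P_{b}/\tr P_{b}
\]
are completely positive. By Schur's lemma, on the two copies of $A$ we have
\[
\Phi_{A}(X)=\sum_{\pm}\tr(P_{A}^{\pm}X)\frac{P_{A}^{\pm}}{\tr P_{A}^{\pm}},\qquad P_{A}^{\pm}=\frac12\Big(1\pm\prod_{i\in A}S_{i}\Big).
\]
It follows that $\Phi_{0}=\sum_{a}\Gamma_{aa}$ and $\Phi_{A}\Gamma_{ab}=\sum_{b'}M_{A}(b,b')\Gamma_{ab'}$. Since $\Phi_{H}=\Phi_{H}\Phi_{0}$, we obtain
\[
\Phi=\sum_{a,b}M(a,b)\Gamma_{ab},\qquad\Phi_{H}=\sum_{a,b}\mu_{a_{[n]}}(b)\Gamma_{ab}.
\]
Thus inequalities between the coefficients imply those between the channels. For the converse, apply the channels to $P_{a}$ and take the trace against $P_{b}$. Finally, the trace of the linear map $\Gamma_{ab}$ is $\delta_{ab}$.
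\end{proof}

\subsection{Cluster duality functions}

Consider the one-site functions $v(a_{i})=1$ and $w(a_{i})=a_{i}$. Under $\mu$, the conditional mean of $a_{i}$ is $\lambda$ if $a_{i}a_{j}=1$, and zero if $a_{i}a_{j}=-1$. Therefore $M_{e}$, with $e=\{i,j\}$, fixes $v\otimes v$ and $w\otimes w$, and
\begin{equation}
M_{e}(v\otimes w)=M_{e}(w\otimes v)=\frac{\lambda}{2}\,(v\otimes v+w\otimes w).\label{eq:local}
\end{equation}
This is a discrete-time form of the domain wall rule of \cite{PTZ}, except that the weights of the two moves add up to $\lambda<1$. We pass to symmetric and skew-symmetric combinations, which resemble those of \cite{PTZ}. For a set $C$ and a sign $\sigma$, let
\[
J_{C}^{\sigma}=v^{\otimes C}+\sigma\,w^{\otimes C}=1+\sigma a_{C}.
\]
In these terms the missing weight $1-\lambda$ becomes the weight of a coalescence.

\begin{lem}\label{lem:dual}
Let $e=\{i,j\}$. If $e$ does not cross $C$, then $M_{e}$ commutes with multiplication by $J_{C}^{\sigma}$. If $B\ni i$ and $C\ni j$ are disjoint, then
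\begin{equation}
M_{e}\big(J_{B}^{\sigma}J_{C}^{\tau}\big)=\frac{\lambda}{2}J_{B\cup j}^{\sigma}J_{C\setminus j}^{\tau}+\frac{\lambda}{2}J_{B\setminus i}^{\sigma}J_{C\cup i}^{\tau}+(1-\lambda)J_{B\cup C}^{\sigma\tau}.\label{eq:dual}
\end{equation}
\end{lem}

\begin{proof}
If $e$ does not cross $C$, the resampling preserves $a_{C}$, which gives the first claim. By (\ref{eq:local}), the left side of (\ref{eq:dual}) equals
\[
1+\sigma\tau a_{B\cup C}+\frac{\lambda\sigma}{2}(a_{B\cup j}+a_{B\setminus i})+\frac{\lambda\tau}{2}(a_{C\cup i}+a_{C\setminus j}).
\]
Expanding the right side gives the same expression.
\end{proof}

A \emph{signed partition} $\Pi$ is a partition of $[n]$ into nonempty clusters $C$, each carrying a sign $\sigma_{C}$. We associate with it the probability measure
\[
\nu_{\Pi}=\prod_{C\in\Pi}\frac{J_{C}^{\sigma_{C}}}{1+\sigma_{C}\theta^{|C|}}\;\mu,
\]
which is $\mu$ conditioned on $a_{C}=\sigma_{C}$ for all clusters. A gate is \emph{active} for $\Pi$ if its sites lie in different clusters.

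We now define a Markov chain $\Pi_{t}$ on signed partitions. An inactive gate changes nothing. Suppose that $e_{t}=\{i,j\}$ is active for $\Pi_{t-1}$, with $i\in B$ and $j\in C$, and put $x=\sigma_{B}\theta^{|B|}$, $y=\sigma_{C}\theta^{|C|}$. Then one of three moves is made, with the following probabilities:
\begin{align}
&j\text{ passes from }C\text{ to }B: && \frac{\lambda}{2}\,\frac{(1+x\theta)(1+y/\theta)}{(1+x)(1+y)},\label{eq:p1}\\
&i\text{ passes from }B\text{ to }C: && \frac{\lambda}{2}\,\frac{(1+x/\theta)(1+y\theta)}{(1+x)(1+y)},\label{eq:p2}\\
&B\text{ and }C\text{ coalesce}: && (1-\lambda)\,\frac{1+xy}{(1+x)(1+y)}.\label{eq:p3}
\end{align}
In the first two moves the signs are kept, and a cluster that becomes empty is deleted. In the third move the new cluster has sign $\sigma_{B}\sigma_{C}$. The three numbers are nonnegative because $|x|,|y|\leq\theta$. They add up to one, as is seen by integrating (\ref{eq:dual}) against $\mu$. A cluster of sign $-1$ becomes empty with probability zero, so the product of all signs is conserved.

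\begin{lem}\label{lem:sandwich}
Fix $a\in\Omega$ and put $\chi=a_{[n]}$. Let $\Pi_{0}$ consist of the singletons $\{i\}$ with signs $a_{i}$, and let $N_{t}$ be the number of clusters of $\Pi_{t}$. Then, for every $b\in\Omega$,
\begin{equation}
\Prob(N_{s}=1)\,\mu_{\chi}(b)\leq M(a,b)\leq\E\big[(1+D)^{N_{s}-1}\big]\,\mu_{\chi}(b).\label{eq:sandwich}
\end{equation}
Moreover, $N_{t-1}-N_{t}\in\{0,1\}$, and at an active gate the value $1$ has conditional probability at least $1-\rho$.
\end{lem}

\begin{proof}
Lemma \ref{lem:dual} says that $\nu_{\Pi_{t-1}}M_{e_{t}}=\E(\nu_{\Pi_{t}}\mid\Pi_{t-1})$. This includes the moves that empty a cluster, since $J_{\emptyset}^{\sigma}=1+\sigma$ is exactly the factor that this cluster contributes to (\ref{eq:p1}) or (\ref{eq:p2}). As $\nu_{\Pi_{0}}$ is the point mass at $a$, we obtain
\begin{equation}
M(a,\cdot)=\E\,\nu_{\Pi_{s}}.\label{eq:mixture}
\end{equation}
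If $N_{s}=1$, then $\nu_{\Pi_{s}}=\mu_{\chi}$. This gives the lower bound in (\ref{eq:sandwich}).

The function
\[
g(x,y)=\frac{(1+x)(1+y)}{1+xy}=1+\frac{x+y}{1+xy}
\]
increases in each variable on $(-1,1)^{2}$, and
\[
g(-\theta,-\theta)=1-\lambda,\qquad g(\theta,\theta)=1+\lambda,\qquad g(\theta^{2},\theta^{2})=\frac{1}{1-\lambda^{2}/2}.
\]
Let $\Pi'$ be obtained from $\Pi$ by coalescing two clusters with parameters $x,y$. Since $J_{B}^{\sigma}J_{C}^{\tau}\leq2J_{B\cup C}^{\sigma\tau}$ pointwise,
\[
\nu_{\Pi}\leq\frac{2}{g(x,y)}\,\nu_{\Pi'}\leq\frac{2}{1-\lambda}\,\nu_{\Pi'}=(1+D)\,\nu_{\Pi'}.
\]
Iterating gives $\nu_{\Pi_{s}}\leq(1+D)^{N_{s}-1}\mu_{\chi}$, and the upper bound follows from (\ref{eq:mixture}).

It remains to consider an active gate. If neither cluster is a singleton of sign $+1$, then $x,y\leq\theta^{2}$. In this case (\ref{eq:p3}) is at least $(1-\lambda)(1-\lambda^{2}/2)=1-\rho$. Otherwise we may assume that $B=\{i\}$ and $x=\theta$. Then both (\ref{eq:p2}) and (\ref{eq:p3}) reduce the number of clusters, and their sum is
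\[
\frac{1}{g(\theta,y)}\geq\frac{1}{1+\lambda}\geq1-\lambda\geq1-\rho.\qedhere
\]
\end{proof}

\section{The number of clusters}\label{sec:count}

By a \emph{cluster process} we mean any random sequence $\Pi_{t}$ of partitions of $[n]$ that starts from the singletons and obeys two rules. An inactive gate leaves the partition unchanged. An active gate may repartition the union of its two clusters in any way, and leaves the other clusters unchanged. We write $N_{t}$ for the number of clusters of $\Pi_{t}$, and $A_{t}$ for the number of active gates up to time $t$.

Since clusters move, a gate that joins two clusters at the beginning of a block may be inactive when its turn comes. Nevertheless, enough gates are always active.

\begin{lem}\label{lem:active}
Let $t<t'$. Consider the graph whose vertices are the clusters of $\Pi_{t}$, two of them being adjacent if one of $e_{t+1},\dots,e_{t'}$ meets both. If this graph has $K$ connected components, then $A_{t'}-A_{t}\geq N_{t}-K$. In particular, $A_{t'}-A_{t}\geq N_{t}-1$ if these gates form a connected block.
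\end{lem}

\begin{proof}
Define auxiliary partitions $Q_{r}$, $t\leq r\leq t'$, starting from $Q_{t}=\Pi_{t}$. If $e_{r}$ is active for $\Pi_{r-1}$, obtain $Q_{r}$ by uniting the classes of $Q_{r-1}$ that meet $e_{r}$. Otherwise put $Q_{r}=Q_{r-1}$.

By induction, every cluster of $\Pi_{r}$ lies in a class of $Q_{r}$. Indeed, an active gate only repartitions a set that lies within one class of $Q_{r}$. Consequently every gate $e_{r}$, active or not, lies within one class of $Q_{r}$, and hence of $Q_{t'}$. So does every cluster of $\Pi_{t}$. Therefore $Q_{t'}$ has at most $K$ classes. The number of classes starts from $N_{t}$, and it drops only at active gates, by at most one at a time.
\end{proof}

\begin{lem}\label{lem:block}
Let $u\geq1$ and $0<\gamma\leq1$. Suppose that, at every active gate of a fixed layout, the conditional mean of $u^{N_{t}-N_{t-1}}$ given the past is at most $\gamma$. Then $u^{N_{t}-1}\gamma^{-A_{t}}$ is a supermartingale. If $e_{t+1},\dots,e_{t'}$ is a connected block, then
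\begin{equation}
\E\,u^{N_{t'}-1}\leq\E\,(u\gamma)^{N_{t}-1}.\label{eq:block}
\end{equation}
\end{lem}

\begin{proof}
Whether a gate is active is determined by the past, so the first claim is a restatement of the hypothesis. By Lemma \ref{lem:active},
\[
u^{N_{t'}-1}\leq\gamma^{N_{t}-1}\,u^{N_{t'}-1}\gamma^{-(A_{t'}-A_{t})}.
\]
The conditional mean of the right side at time $t$ is at most $(u\gamma)^{N_{t}-1}$.
\end{proof}

Suppose that $N_{t}$ never increases, and that it decreases at each active gate with conditional probability at least $1-p$, where $0<p<1$. Then Lemma \ref{lem:block} applies to every $u\geq1$ with $\gamma=p+(1-p)/u$, that is, with $u\gamma=1+p(u-1)$. Using it for each of $m$ blocks, from the last to the first, we find
\begin{equation}
\E(1+\delta)^{N_{s}-1}\leq(1+p^{m}\delta)^{n-1},\qquad\delta\geq0.\label{eq:thinning}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
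Since $D\geq1$, we have $\Prob(N_{s}>1)\leq\E(1+D)^{N_{s}-1}-1$. Hence Lemmas \ref{lem:chain} and \ref{lem:sandwich} give
\begin{equation}
\varepsilon_{2}\leq\max_{a\in\Omega}\E(1+D)^{N_{s}-1}-1.\label{eq:epsN}
\end{equation}
Now (\ref{eq:main}) follows from (\ref{eq:thinning}) with $p=\rho$ and $\delta=D$. If $Dn\rho^{m}\leq\varepsilon/2$, then the right side of (\ref{eq:main}) is at most $e^{\varepsilon/2}-1\leq\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frame}]
The frame potential is the trace of the linear map $\Phi^{*}\Phi$. By Lemma \ref{lem:chain}, applied to the layout followed by its reverse, it equals the trace of
\[
T=M_{e_{1}}\cdots M_{e_{s}}M_{e_{s}}\cdots M_{e_{1}}.
\]
This doubled layout has $2m$ blocks.

The indicator of $a\in\Omega$ is $\mathbf{1}_{a}=2^{-n}\prod_{i}J_{\{i\}}^{a_{i}}$. We apply (\ref{eq:dual}) to it repeatedly. This time we read $\lambda/2$, $\lambda/2$ and $1-\lambda$ directly as probabilities, and we retain the empty clusters as separate objects. The motion of the clusters then does not depend on $a$. The sign of a cluster $C$ is $a_{o(C)}$, where $o(C)$ is the set of initial singletons that have coalesced into it. The sets $o(C)$ are nonempty and partition $[n]$. Thus
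\[
\tr T=\sum_{a}(T\mathbf{1}_{a})(a)=\E\;2^{-n}\sum_{a}\prod_{C}\big(1+a_{o(C)}a_{C}\big),
\]
with the product over the final clusters. Expanding it, we see that the random variable on the right counts the families $\mathcal{S}$ of clusters for which
\[
\bigcup_{C\in\mathcal{S}}o(C)=\bigcup_{C\in\mathcal{S}}C.
\]
The nonempty members of $\mathcal{S}$ determine the right side, and the left side determines $\mathcal{S}$. So there are at most $2^{N}$ such families, where $N$ is the final number of nonempty clusters. The nonempty clusters form a cluster process to which (\ref{eq:thinning}) applies with $p=\lambda$. Taking $\delta=1$ gives $F\leq2(1+\lambda^{2m})^{n-1}$.

For the lower bound, let $O$ and $E$ consist of the pairs $\{j,j+1\}$, $1\leq j<n$, with $j$ odd and even respectively. Take the $m$ blocks $(O,E),(E,O),\dots$. Then $T$ is a product of $2m+1$ alternating layers, the first and last being $O$. Put $f_{j}=a_{1}\cdots a_{j}$ for $0\leq j\leq n$. By (\ref{eq:local}), the gate $\{j,j+1\}$ maps $f_{j}$ to $\frac{\lambda}{2}(f_{j-1}+f_{j+1})$ and fixes the other $f_{l}$. Since $T$ is positive semidefinite on $L^{2}(\mu)$, its trace is at least its trace on the invariant span of the $f_{j}$. In this basis all entries of $T$ are nonnegative. The diagonal entry is $1$ for $j=0$ and $j=n$. For even $j$ with $m<j<n-m$ it is
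\[
\lambda^{2m}\,4^{-m}\binom{2m}{m}\geq\frac{\lambda^{2m}}{2\sqrt{m}},
\]
and there are at least $n/2-m-1$ such $j$.
\end{proof}

\section{Random layouts}\label{sec:random}

We run the chain (\ref{eq:p1})--(\ref{eq:p3}) along the random layout, using auxiliary randomness independent of it. Conditioning on the past of the chain then gives no information about the future gates beyond that contained in the past gates. Averaging (\ref{eq:sandwich}) over the layout shows that both (\ref{eq:sandwich}) and (\ref{eq:epsN}) remain valid. We write $X_{t}=N_{t}-1$.

\begin{proof}[Proof of Theorem \ref{thm:iid}]
An active gate crosses exactly two clusters. Hence, if $N_{t}\geq2$, the next gate is active with probability at least $N_{t}\varphi/2$. By Lemma \ref{lem:sandwich}, $X_{t}$ decreases by one with conditional probability at least $rX_{t}$, where $r=(1-\rho)\varphi/2$, and otherwise stays unchanged. For $j\geq1$ and $X_{t}\geq1$ this gives
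\[
\E\bigg[\binom{X_{t+1}}{j}\,\bigg|\,\Pi_{t}\bigg]\leq\binom{X_{t}}{j}-rX_{t}\binom{X_{t}-1}{j-1}=(1-rj)\binom{X_{t}}{j}.
\]
Therefore $\E\binom{X_{s}}{j}\leq e^{-rjs}\binom{n-1}{j}$ for all $j\geq0$. Multiplying by $D^{j}$, summing over $j$ and using (\ref{eq:epsN}), we get the upper bound.

For the lower bound, note that $M=T^{s}$, where $T=\E M_{e_{1}}$ is positive semidefinite on $L^{2}(\mu)$ and preserves the kernel of $M_{[n]}$. Let $R$ attain the minimum defining $\varphi$. The function $f=a_{R}-M_{[n]}a_{R}$ is nonzero, lies in this kernel, and is fixed by every gate that does not cross $R$. Thus $\langle f,Tf\rangle\geq(1-\varphi)\langle f,f\rangle$. So the kernel contains an eigenfunction $\psi$ of $T$ with an eigenvalue $\beta\geq1-\varphi$. By Lemma \ref{lem:chain},
\[
\beta^{s}\|\psi\|_{\infty}=\|(M-M_{[n]})\psi\|_{\infty}\leq\varepsilon_{2}\|\psi\|_{\infty}.\qedhere
\]
\end{proof}

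\begin{proof}[Proof of Theorem \ref{thm:regular}]
(a) In a deterministic layout any $hn$ consecutive gates cross every nonempty proper subset, so they form a connected block. Thus (\ref{eq:thinning}) holds with $p=\rho$ and $m=\lfloor s/(hn)\rfloor$, since the remaining gates cannot increase $N_{t}$. As $\rho^{m}\leq\zeta$, the claim follows from (\ref{eq:epsN}). For independent and identically distributed pairs, the union bound gives $\varphi\geq1/(2hn)$, and we apply Theorem \ref{thm:iid}.

(b) Condition on the past at a time $t$ with $N_{t}\geq2$. Let $L$ be the number of clusters of $\Pi_{t}$ crossed by at least one of the next $hn$ gates. The conditional mean of $L$ is at least $N_{t}/2$. In the graph of Lemma \ref{lem:active} these $L$ vertices are not isolated, so at least $L/2$ gates are active. By Lemma \ref{lem:sandwich}, the mean decrease of the number of clusters is at least $(1-\rho)N_{t}/4$. Hence
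\[
\E X_{t+hn}\leq\Big(1-\frac{1-\rho}{4}\Big)\E X_{t},
\]
and $\Prob(N_{s}>1)\leq\E X_{s}\leq n\zeta$. The first claim follows from (\ref{eq:sandwich}) and Lemma \ref{lem:chain}. If $n\zeta<1$, it says that $\Phi=(1-n\zeta)\Phi_{H}+n\zeta\Psi$ for a channel $\Psi$. The second claim follows, because any two channels are at diamond distance at most $2$.

(c) Divide time into periods of $n$ gates. Independently, with probability $1/2$ each, let a period consist either of the $n$ edges of a ring or of $n$ copies of $\{1,2\}$. The $2n$ gates following any time $t$ contain a whole period that is independent of the past, so the layout is $2$-regularly connected. With probability at least $2^{-\lceil s/n\rceil}$ all the first $s$ gates are $\{1,2\}$. The collision probability of that layout is
\[
\frac{2}{q^{2}+1}\Big(\frac{2}{q+1}\Big)^{n-2}\geq\frac{Z_{H}}{2}\Big(\frac{2q}{q+1}\Big)^{n-2}.\qedhere
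\]
\end{proof}

\section{Higher moments}\label{sec:higher}

For general $k$ we work with the channels themselves. The role of $\nu_{\Pi}$ is played by
\[
\Phi_{\Pi}=\prod_{C\in\Pi}\Phi_{C},
\]
where $\Pi$ is now a partition without signs. The identity (\ref{eq:dual}) is replaced by the first inequality below. It is a form of the gluing lemma of \cite{SHH}, see also \cite{LL}. We include a proof, based on the approximate twirl used in \cite{SHH}, in order to fix the constants.

\begin{lem}\label{lem:glue}
Let $q\geq24k^{2}$, let $B\ni i$ and $C\ni j$ be disjoint, and put $e=\{i,j\}$. Then
\begin{equation}
\Phi_{e}\Phi_{B}\Phi_{C}\succeq\frac{7}{8}\,\Phi_{B\cup C},\qquad\Phi_{B}\Phi_{C}\preceq2\,k!\,\Phi_{B\cup C}.\label{eq:glue}
\end{equation}
\end{lem}

\begin{proof}
Put $\kappa=k(k-1)/(2q)\leq1/48$, and let $\cyc(\pi)$ be the number of cycles of a permutation $\pi$ of $k$ objects. For $d\geq q$, Jucys' identity \cite{Jucys} in the group algebra reads
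\[
W_{d}:=\sum_{\pi}d^{\cyc(\pi)-k}\,\pi=\prod_{l=2}^{k}\Big(1+\frac{1}{d}\sum_{l'<l}(l'\,l)\Big),
\]
where the factors commute. The element $W_{d}$ is central. In any unitary representation the inner sum is self-adjoint with norm at most $l-1$, so the spectrum of $W_{d}$ lies in $[1-\kappa,e^{\kappa}]$.

Let $R_{A}(\pi)$ permute the $k$ copies of a nonempty set $A$, and put $d=q^{|A|}$. Define
\[
\widetilde{\Phi}_{A}(X)=d^{-k}\sum_{\pi}\tr\big(R_{A}(\pi)^{-1}X\big)R_{A}(\pi).
\]
By Schur--Weyl duality, $\Phi_{A}$ is the orthogonal projection onto the span of the $R_{A}(\pi)$. Checking on this span and on its orthogonal complement, we find $\widetilde{\Phi}_{A}(X)=\Phi_{A}(X)R_{A}(W_{d})$. If $V\geq0$ commutes with all $R_{A}(\pi)$, the map $X\mapsto\Phi_{A}(X)V=V^{1/2}\Phi_{A}(X)V^{1/2}$ is completely positive. Hence
\begin{equation}
(1-\kappa)\Phi_{A}\preceq\widetilde{\Phi}_{A}\preceq e^{\kappa}\Phi_{A}.\label{eq:tilde}
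\end{equation}

A map $\Psi$ is completely positive if and only if its Choi matrix $\sum_{x,y}|x\rangle\langle y|\otimes\Psi(|x\rangle\langle y|)$ is positive semidefinite. The Choi matrix of $\widetilde{\Phi}_{A}$ is
\[
G_{A}=d^{-k}\sum_{\pi}R_{A}(\pi)\otimes R_{A}(\pi).
\]
This is $d^{-k}k!$ times the projection onto the vectors invariant under simultaneous permutations of the input and output copies of $A$. A vector that is invariant for $B$ and for $C$ separately is invariant for $B\cup C$. Thus $G_{B}\otimes G_{C}\leq k!\,G_{B\cup C}$. Together with (\ref{eq:tilde}) and $e^{\kappa}(1-\kappa)^{-2}\leq2$, this proves the second inequality in (\ref{eq:glue}).

For the first one, we use
\[
\widetilde{\Phi}_{e}\big(R_{\{i\}}(\alpha)\otimes R_{\{j\}}(\beta)\big)=\sum_{\pi}q^{\cyc(\alpha\pi^{-1})-k}\,q^{\cyc(\beta\pi^{-1})-k}\,R_{e}(\pi).
\]
Taking $\alpha\pi^{-1}$, $\beta\pi^{-1}$ and $\pi$ as summation variables, we see that the Choi matrix of $\widetilde{\Phi}_{e}\widetilde{\Phi}_{B}\widetilde{\Phi}_{C}$ equals
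\[
R'(W_{q})\,R''(W_{q})\,G_{B\cup C}.
\]
Here $R'$ permutes the input copies of $B$ together with the output copies of $B\setminus i$, and $R''$ does the same for $C$ and $C\setminus j$. The three factors commute because $W_{q}$ is central. So their product is at least $(1-\kappa)^{2}G_{B\cup C}$. Using (\ref{eq:tilde}) four times, we obtain
\[
\Phi_{e}\Phi_{B}\Phi_{C}\succeq e^{-3\kappa}(1-\kappa)^{3}\,\Phi_{B\cup C},
\]
and $e^{-3\kappa}(1-\kappa)^{3}\geq1-6\kappa\geq7/8$.
\end{proof}

In \cite{SHH} the errors of all gluing steps are added up, which requires overlaps whose dimension grows with $n$. We instead treat a failed gluing as the birth of a new cluster, which later gates can remove.

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Let $\mathcal{C}$ be the set of channels $\Psi$ with $\Psi\Phi_{H}=\Phi_{H}\Psi=\Phi_{H}$. It is closed under composition and contains all $\Phi_{\Pi}$.

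Let $e=\{i,j\}$ be active for $\Pi$, with $i\in B$ and $j\in C$. Let $\Pi^{+}$ be obtained by coalescing $B$ and $C$. Let $\Pi^{-}$ be obtained by replacing them with $e$, $B\setminus i$ and $C\setminus j$, omitting empty sets. By Lemma \ref{lem:glue},
\[
\Psi_{\Pi,e}=8\,\Phi_{e}\Phi_{\Pi}-7\,\Phi_{\Pi^{+}}
\]
belongs to $\mathcal{C}$. Every cluster of $\Pi^{-}$ lies in a cluster of $\Pi^{+}$. Every cluster of $\Pi^{-}$ other than $e$ is disjoint from $e$ and lies in a cluster of $\Pi$. Hence $\Phi_{\Pi^{-}}\Psi_{\Pi,e}=\Psi_{\Pi,e}$, and therefore
\begin{equation}
\Phi_{e}\Phi_{\Pi}=\Big(\frac{7}{8}\,\Phi_{\Pi^{+}}+\frac{1}{8}\,\Phi_{\Pi^{-}}\Psi_{\Pi,e}\Big)\Phi_{\Pi}.\label{eq:step}
\end{equation}
For an inactive gate, $\Phi_{e}\Phi_{\Pi}=\Phi_{\Pi}$.

Consider the cluster process that moves at an active gate to $\Pi^{+}$ with probability $7/8$, and to $\Pi^{-}$ with probability $1/8$. Since $\Phi_{0}=\Phi_{\Pi_{0}}$, iteration of (\ref{eq:step}) gives
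\begin{equation}
\Phi=\E\big[\Phi_{\Pi_{s}}\Psi_{s}\Phi_{\Pi_{s-1}}\cdots\Psi_{1}\Phi_{\Pi_{0}}\big]\label{eq:history}
\end{equation}
with random channels $\Psi_{t}\in\mathcal{C}$. Put $Y=\min_{0\leq t\leq s}(N_{t}-1)$. If $Y=0$, one factor in (\ref{eq:history}) is $\Phi_{H}$, and then so is the whole product. In general, the second inequality in (\ref{eq:glue}) gives $\Phi_{\Pi_{t}}\preceq(2\,k!)^{N_{t}-1}\Phi_{H}$. Using this at a time when the minimum is attained, we get
\[
\Prob(Y=0)\,\Phi_{H}\preceq\Phi\preceq\E\big[(2\,k!)^{Y}\big]\,\Phi_{H}.
\]
Consequently,
\begin{equation}
\varepsilon_{k}\leq\sum_{l\geq1}(2\,k!)^{l}\,\Prob(Y\geq l).\label{eq:epsY}
\end{equation}

The partition $\Pi^{-}$ has at most one cluster more than $\Pi$. So Lemma \ref{lem:block} applies for $1\leq u\leq2$ with $\gamma=7/(8u)+u/8$, and
\[
u\gamma=\frac{7+u^{2}}{8}\leq1+\frac{3}{8}(u-1).
\]
Let $m_{1}=\lceil\ln n/\ln(8/3)\rceil$, so that $m_{1}\leq3\ln n$. Let $t_{1}$ be the end of the first $m_{1}$ blocks. Iterating (\ref{eq:block}), we find
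\[
\E\,2^{N_{t_{1}}-1}\leq\big(1+(3/8)^{m_{1}}\big)^{n-1}\leq(1+1/n)^{n-1}\leq3.
\]
There remain $m_{2}=m-m_{1}\geq3\ln(4\,k!/\varepsilon)$ blocks. On the event $Y\geq l$, each of them contains at least $l$ active gates by Lemma \ref{lem:active}, and $N_{s}-1\geq l$. We apply the supermartingale of Lemma \ref{lem:block} from time $t_{1}$, with $u=2$ and $\gamma=11/16$. This gives
\[
\Prob(Y\geq l)\leq3\cdot2^{-l}\,(11/16)^{lm_{2}}.
\]
Since $3\ln(16/11)>1$, we have $k!\,(11/16)^{m_{2}}\leq\varepsilon/4$. Substitution into (\ref{eq:epsY}) yields
\[
\varepsilon_{k}\leq3\sum_{l\geq1}(\varepsilon/4)^{l}\leq\varepsilon.\qedhere
\]
\end{proof}

\end{document}
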